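\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\g{{\mathfrak g}}
\def\fb{{\mathfrak b}}
\def\fn{{\mathfrak n}}
\def\fs{{\mathfrak s}}
\def\se{{\mathsf e}}
\def\sff{{\mathsf f}}
\def\sh{{\mathsf h}}
\def\sn{{\mathsf n}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}

\newtheorem{them}{Theorem}[section]
\newtheorem{lem}[them]{Lemma}
\newtheorem{coro}[them]{Corollary}
\newtheorem{pro}[them]{Proposition}

\numberwithin{equation}{section}

\begin{document}
\title[Toda systems with several sources]
{Classification of solutions of Toda systems with several singular sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

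\begin{abstract}
We study the open Toda system of an arbitrary complex simple Lie algebra,
\[(u_i)_{z\bar z}+\sum_{j=1}^Na_{ij}e^{u_j}=\pi\sum_{l=1}^m\gamma_{il}\delta_{p_l}\quad\text{in }\R^2,\]
with any number of sources of any real strengths $\gamma_{il}>-1$. We prove that the solutions with given finite masses form a finite union of symmetric spaces, each generated by one holomorphic curve. The same holds on every compact Riemann surface. The number of these spaces has a bound that is independent of the conformal structure and of the positions of the sources. For fixed positions it grows at most polynomially with the strengths.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $N$ and dimension $r$, with Cartan matrix $(a_{ij})$. The Toda system of $\g$ with sources at distinct points $p_1,\dots,p_m$ is
\begin{equation}\label{toda}
(u_i)_{z\bar z}+\sum_{j=1}^Na_{ij}e^{u_j}=\pi\sum_{l=1}^m\gamma_{il}\delta_{p_l}\quad\text{in }\R^2,\qquad i=1,\dots,N,
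\end{equation}
where $\gamma_{il}>-1$. A solution is smooth away from the sources and equals $2\gamma_{il}\log|z-p_l|+O(1)$ near $p_l$. We consider solutions with finite masses
\begin{equation}\label{mass}
M_i=\int_{\R^2}e^{u_i}<\infty .
\end{equation}
By \cite{LMN} it is enough that one $M_i$ be finite. For $N=1$, (\ref{toda}) is the Liouville equation, and $4e^{u}|dz|^2$ is a metric of curvature $1$ with conical singularities.

Without sources, the solutions were classified by Chen-Li \cite{CL} for $N=1$ and by Jost-Wang \cite{JW} for $SU(N+1)$. They come from one rational curve and form the symmetric space $PSL(N+1,\C)/PSU(N+1)$. Eremenko \cite{E1} treated masses of polynomial growth. One source was allowed by Lin-Wei-Ye \cite{LWY} for $SU(N+1)$, and by Karmakar-Lin-Nie-Wei \cite{KLNW} and Li-Mu-Nie-Shi-Wei-Xu \cite{LMN} for all $\g$. The solution space is then again a single symmetric space. The reason is that a solution determines a linear differential equation, and for $m\le1$ the strengths determine this equation.

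For $m\ge2$ the equation contains accessory parameters, which are subject to the transcendental condition that the monodromy be unitary. Existence and non-existence results can be found in \cite{HWY}. For $N=1$, Eremenko conjectured that only finitely many values of the parameters occur \cite{E3}, and proved this for four singular points on the sphere \cite{E2}. Finiteness for second order equations was recently established by Tan \cite{Tan}, together with counting bounds in smooth families of marked surfaces. For $SU(3)$ on a torus, Chen-Lin \cite[Question 1]{ChL} asked whether there are finitely many solutions whenever a priori estimates hold. They proved this for non-critical integer strengths, where the condition on the parameters is algebraic.

Here we treat all Lie algebras and all strengths, critical or not. Let $G$ be the adjoint group of $\g$ and $K$ a maximal compact subgroup. Let $v_1,\dots,v_N$ be unit highest weight vectors of the fundamental representations. For $c\in G$, the norm $\|cv_j\|$ is defined by lifting $c$ to the simply connected group. We write $Z_G(\rho)$ and $Z_K(\rho)$ for the centralizers of the image of a representation $\rho$.

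\begin{them}\label{Main1}
Let $m\ge2$, $-1<\gamma_{il}\le\Gamma$ and $0<M_i\le\Gamma$. There are finitely many multivalued holomorphic maps $F_1,\dots,F_\nu:\C\setminus\{p_1,\dots,p_m\}\to G$, $\nu\ge 0$, with monodromies $\rho_1,\dots,\rho_\nu$ in $K$, such that the solutions of (\ref{toda}) with masses $M_i$ are exactly
\begin{equation}\label{form}
u_i=-\sum_{j=1}^Na_{ij}\log\|cF_\alpha v_j\|^2,\qquad c\in Z_G(\rho_\alpha),\quad 1\le\alpha\le\nu .
\end{equation}
The solution space is the disjoint union of the symmetric spaces $Z_G(\rho_\alpha)/Z_K(\rho_\alpha)$. Moreover,
\[\nu\le C(\g,m,\Gamma),\qquad \nu\le C(\g,p_1,\dots,p_m)\,(1+\Gamma)^{(m+1)(r-N)-2r}.\]
\end{them}

Some of these spaces may be points. The case $m\le1$ is included by adding sources of strength zero. For $m\ge2$ the masses have to be prescribed, because they can vary continuously, as the third angle of a spherical triangle does.

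Theorem \ref{Main1} follows from a geometric statement. Let $X$ be a compact Riemann surface of genus $g$ and $S=\{p_1,\dots,p_m\}\subset X$, with $m\ge1$ and $2g-2+m>0$. A \emph{solution on $(X,S)$} consists of $N$ conformal metrics $e^{u_i}|dz|^2$ on $X\setminus S$ that satisfy (\ref{toda}) in every local coordinate of $X$. The number of accessory parameters is
\[d=(g-1)r+m(r-N)/2 .\]

\begin{them}\label{Main2}
Let $\Gamma\ge0$ and $-1<\gamma_{il}\le\Gamma$. The solutions on $(X,S)$ form a disjoint union of finitely many families $Z_G(\rho_\alpha)/Z_K(\rho_\alpha)$, given in local coordinates by (\ref{form}). Their number $\nu$ satisfies
\begin{align}
\nu&\le C(\g,g,m,\Gamma),\label{unif}\\
\nu&\le C(\g,X,S)\,(1+\Gamma)^{2d}.\label{poly}
\end{align}
\end{them}

In (\ref{unif}) the surface may degenerate and the sources may collide. As far as we know, both bounds are new even for $N=1$.

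The exponent in (\ref{poly}) cannot be replaced by one smaller than $d$. Take $N=1$, $m$ points on a circle in the sphere, and all strengths equal to an even integer $\Gamma$. Then $\nu$ is a Kostka number \cite[Section 7]{E3}, which has order $\Gamma^{m-3}=\Gamma^d$. We do not know whether $2d$ can be lowered to $d$, or whether the constant in (\ref{poly}) can be made independent of $(X,S)$. The constant in (\ref{unif}) is not effective, and we do not decide when $\nu>0$.

The idea of complexifying the reality of the traces, and showing that the resulting analytic set is asymptotically totally real, appears in Tan's work \cite{Tan}. See also Baba \cite{Baba}. The main point in higher rank is Proposition \ref{key}: the traces of the monodromy, known up to a superexponentially small error, determine the limiting spectral curve. It is inspired by the relation between WKB analysis and buildings \cite{KNPS}, but its proof is elementary and covers reducible monodromy and multiple eigenvalues. As a by-product, the discreteness of real opers, proved by Dimakis-Wentworth \cite{DW} for $SL_n$ on closed surfaces, extends to all $\g$ (Corollary \ref{real}).

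\section{Analytic aspects of the Toda system}

In this section we describe isolated singularities and prove an estimate that is independent of the conformal structure. Let $\alpha_i$ be the simple roots and $e_i,f_i,h_i$ Chevalley generators, with $a_{ij}=\alpha_i(h_j)$. Let $\DD$ be the unit disk.

We use the inequality of Brezis-Merle \cite{BM}: if $v$ vanishes on the boundary of a disk and $0<\delta<4\pi$, then $\int\exp\big((4\pi-\delta)|v|/\|\Delta v\|_{L^1}\big)$ is bounded in terms of $\delta$ and the disk. It implies that $e^{|V|}\in L^p_{loc}$ for all $p<\infty$ when $V$ is the logarithmic potential of a compactly supported $L^1$ function. The first lemma is known, see \cite{LMN}.

\begin{lem}\label{sing}
Let $u$ solve the Toda system without sources in a punctured disk about $0$, with all $e^{u_i}$ integrable. Then $u_i-2\gamma_i\log|z|$ is continuous at $0$ for some $\gamma_i>-1$. In the coordinate $w=\log z$, all derivatives of positive order of $u_i(e^w)-2\gamma_i\re w$ tend to $0$ as $\re w\to-\infty$.
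\end{lem}

\begin{proof}
On a small disk, let $V_j\ge0$ be the logarithmic potential with $-\Delta V_j=4e^{u_j}$. The function $\eta_i=u_i-\sum_ja_{ij}V_j$ is harmonic off $0$, and $e^{\eta_i/2}$ is integrable. The mean value inequality gives $\eta_i\le-4\log|z|+C$. By B\^ocher's theorem, $\eta_i-2\gamma_i\log|z|$ is harmonic across $0$ for some $\gamma_i$. H\"older's inequality gives $|z|^{2\gamma_i}\in L^p$ for all $p<1$, so $\gamma_i\ge-1$. If $\gamma_j>-1$, then $e^{u_j}\in L^p$ for some $p>1$, and $V_j$ is continuous.

Suppose that $J=\{j:\gamma_j=-1\}$ is not empty. Let $\sum_{i\in J}c_i\alpha_i$ be the sum of the positive roots of the subsystem generated by $J$. Then $c_i>0$, and $\sum_{i\in J}c_ia_{ij}=2$ for $j\in J$. Hence $\sum_{i\in J}c_i(u_i+2\log|z|)$ is bounded below. This gives $\max_ie^{u_i}\ge c|z|^{-2}$, a contradiction.

Finally, $u_i(e^w)-2\gamma_i\re w$ tends to a constant, and its Laplacian is a linear combination of the functions $e^{u_j(e^w)+2\re w}$, which tend to $0$. Elliptic estimates give the last assertion.
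\end{proof}

For a solution on $(X,S)$, the Gauss-Bonnet formula reads
\begin{equation}\label{GB}
\sum_{j}a_{ij}\int_Xe^{u_j}=\pi\Big(2-2g+\sum_l\gamma_{il}\Big).
\end{equation}
By a \emph{coordinate disk} we mean an injective holomorphic map $\DD\to X\setminus S$.

\begin{pro}\label{circle}
Fix $\g,g,m,\Gamma$. Consider a sequence of solutions with strengths at most $\Gamma$, on possibly different surfaces, each written in some coordinate disk. Along a subsequence, all derivatives of $u_i$ of positive order are bounded on some circle $|z|=R$, $\frac12<R<\frac34$.
\end{pro}

\begin{proof}
The masses are bounded by (\ref{GB}). We first bound $\nabla u_i$ in $L^1$, by the truncation method of \cite{BG}. Let $e^U|dz|^2$ be the complete hyperbolic metric of $X\setminus S$. The function $b=u_i-U$ tends to $-\infty$ at $S$, and $\int_{X\setminus S}|\Delta b|\le C$. Testing with $\min\{(b-a)_+,1\}$, we get
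\[\int_{\{a<b<a+1\}}|\nabla b|^2\le C\quad\text{for all }a\in\R .\]
Subtract a constant so that $b$ has median $0$ on $\DD$. The Sobolev-Poincar\'e inequality bounds the $L^8(\DD)$ norm of the truncation of $b$ at $\pm k$ by $Ck^{1/2}$. So the area of $\{|b|\ge k\}\cap\DD$ is at most $Ck^{-4}$, and
\[\int_\DD|\nabla b|\le C+C\sum_{k\ge1}k^{-2}.\]
On $\DD$ we have $e^U=4|\varphi'|^2(1-|\varphi|^2)^{-2}$ with $\varphi:\DD\to\DD$ univalent. The distortion theorem and the Schwarz lemma bound $\nabla U$ on $|z|\le\frac34$. Hence $\nabla u_i$ is bounded in $L^1$ there.

Pass to a subsequence along which the measures $\sum_je^{u_j}$ converge weakly. All but finitely many points of $\{|z|<\frac34\}$ are centers of disks on which $\|\Delta u_i\|_{L^1}<\pi$ for all $i$ and all late terms of the sequence. On such a disk write $u_i=v+\eta$, with $\eta$ harmonic and $v=0$ on the boundary. Then $e^{2|v|}$ and $\nabla v$ are bounded in $L^1$. So are $\nabla\eta$ and $\eta_+\le e^{u_i}+|v|$. On smaller disks, $\eta$ is therefore bounded above and has bounded derivatives, and $e^{u_i}$ is bounded in $L^2$. Elliptic estimates now bound $u_i$ from above, and then bound all its derivatives of positive order. Choose $R$ so that the circle avoids the exceptional points.
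\end{proof}

\section{Geometric aspects of the Toda system}

We recall the correspondence between solutions and opers in the form we need. Compare \cite{DS,BD,KLNW,LMN}.

We regard $\g$ and $G$ as sets of $r\times r$ matrices through the adjoint representation, with $e_i^*=f_i$, $h_i^*=h_i$ and $K=G\cap U(r)$. Elements of $K$ have real trace. Let $\fb$ be the Borel subalgebra containing all $e_i,h_i$, and $\fn=[\fb,\fb]$. Put $\sff=\sum f_i$, define $\sh$ by $\alpha_i(\sh)=1$, and choose $\se\in\sum\C e_i$ with $[\se,\sff]=2\sh$. Let $\fs$ be the centralizer of $\se$. We use the following facts \cite{Ko}.
\begin{itemize}
\item $\fs$ has a basis $s_1=\se,s_2,\dots,s_N$ with $[\sh,s_j]=(d_j-1)s_j$, where $d_j\ge2$ and $\sum(2d_j-1)=r$.
\item $\operatorname{ad}\sff$ is injective on $\fn$, and $\fb=\fs\oplus[\sff,\fn]$.
\item If $s\in\fs$ and $\sff+s$ is nilpotent, then $s=0$.
\end{itemize}
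The second fact gives the Drinfeld-Sokolov gauge. For every smooth $\fb$-valued function $\beta$ there is a unique $\exp\fn$-valued $\sn$ with
\[\sn^{-1}(\sff+\beta)\sn+\sn^{-1}\sn_z\in\sff+\fs .\]
One finds $\log\sn$ degree by degree in the grading by $\sh$, as a polynomial in $\beta$ and its $z$-derivatives.

\subsection{From solutions to holomorphic frames}
On a simply connected plane domain, a \emph{frame} is a holomorphic map $F$ into $G$ with
\[F^{-1}F_z=\sff+q,\qquad q=\sum q_js_j .\]

\begin{lem}\label{frame}
Let $F=\phi\,e^{-\Omega/2}\sn$ be the Iwasawa decomposition of a frame, with $\phi\in K$, $\Omega\in\sum\R h_i$ and $\sn\in\exp\fn$. Then
\[u_i=\alpha_i(\Omega)=-\sum_ja_{ij}\log\|Fv_j\|^2\]
solves the Toda system without sources. Every solution comes from a frame, which is unique up to left multiplication by $K$. The functions $q_j$ are universal polynomials in $\partial_z^k\Omega$, $k\ge1$.
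\end{lem}

\begin{proof}
For a frame, $\phi^{-1}\phi_z\in\sum e^{u_i/2}f_i+\fb$ and $\phi^{-1}\phi_{\bar z}\in\frac12\Omega_{\bar z}+\fn$. Since $\phi$ is unitary, this forces
\begin{equation}\label{lax}
\phi^{-1}\phi_z=\sum e^{u_i/2}f_i-\tfrac12\Omega_z,\qquad\phi^{-1}\phi_{\bar z}=-(\phi^{-1}\phi_z)^* .
\end{equation}
The integrability condition of (\ref{lax}) is $\Omega_{z\bar z}+\sum e^{u_j}h_j=0$, which is the Toda system. Also $\|Fv_j\|^2=e^{-\omega_j(\Omega)}$, where the fundamental weights $\omega_j$ satisfy $\alpha_i=\sum a_{ij}\omega_j$.

Conversely, a solution determines $\phi$ by (\ref{lax}), up to $K$. The map $\psi=\phi e^{-\Omega/2}$ satisfies $\psi^{-1}\psi_z=\sff-\Omega_z$ and $\psi^{-1}\psi_{\bar z}\in\fn$. There is a unique $\sn$ such that $F=\psi\sn$ satisfies $F^{-1}F_z=\sff+q$ with $q\in\fs$. Then $V=F^{-1}F_{\bar z}\in\fn$ and $q_{\bar z}-V_z=[\sff+q,V]$. If $V_k$ were the lowest graded component of $V$ not vanishing identically, we would get $[\sff,V_k]\in\fs$, so $V_k=0$. Thus $V=0$ and $F$ is a frame.
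\end{proof}

\subsection{Opers and their residues}
Under a change of coordinate $z=z(w)$, the function $u_i$ becomes $u_i+\log|z'|^2$. A direct computation shows that $F$ and $q$ become
\begin{equation}\label{change}
F\,(z')^{-\sh}\exp\Big(-\frac{z''}{2z'}\,\se\Big),\qquad
\sum_j(z')^{d_j}q_js_j-\tfrac12\{z,w\}\,\se ,
\end{equation}
where $\{z,w\}$ is the Schwarzian derivative.

An \emph{oper} on $(X,S)$ is a collection of holomorphic $\fs$-valued functions $q$ in the charts of $X\setminus S$, related by (\ref{change}), with the following property. If $z$ is a coordinate centered at $p_l$, then $q$, written in the coordinate $\log z$, extends holomorphically in $z$ to $z=0$. Its value there is the \emph{residue} at $p_l$. Continuation of a frame defines the monodromy $\rho_q:\pi_1(X\setminus S)\to G$, up to conjugation. We call $q$ \emph{unitary} if $\rho_q$ can be conjugated into $K$.

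For $\gamma_l=(\gamma_{1l},\dots,\gamma_{Nl})$, define $\xi_l$ in the Cartan subalgebra by $\alpha_i(\xi_l)=1+\gamma_{il}$. Let $\sff+\kappa(\gamma_l)$ be the element of $\sff+\fs$ conjugate to $\sff-\xi_l$ under $\exp\fn$. The component $\kappa_j(\gamma_l)$ is a homogeneous polynomial of degree $d_j$ in $\xi_l$. The map $\kappa$ is injective, since $\sff-\xi_l$ is conjugate to $-\xi_l$ and distinct points of the positive chamber are not conjugate. Let $\Op(\gamma)$ be the set of opers with residue $\kappa(\gamma_l)$ at $p_l$ for each $l$.

Let $\zeta\in\DD$ be the uniformizing coordinate of $X\setminus S$, and let $\Pi$ be the deck group, which is free. The oper that vanishes in the coordinate $\zeta$ has zero residues. In this coordinate, opers are therefore identified with the elements of $\bigoplus_jH^0(X,\cL^{d_j})$, where $\cL=\omega_X(S)$. Since $H^1(X,\cL^{d_j}(-S))=0$, all residues can be prescribed. By Riemann-Roch, $\Op(\gamma)$ is an affine space over
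\[\cB=\bigoplus_jH^0(X,\cL^{d_j}(-S)),\qquad\dim\cB=d .\]

\subsection{From unitary opers to solutions}

\begin{pro}\label{corr}
The map $u\mapsto q$ sends the solutions on $(X,S)$ onto the unitary opers in $\Op(\gamma)$. If $F$ is a frame of $q$ with monodromy $\rho$ in $K$, the solutions over $q$ are those with frames $cF$, $c\in Z_G(\rho)$. They are parametrized by $Z_G(\rho)/Z_K(\rho)$.
\end{pro}

\begin{proof}
By Lemma \ref{frame}, a frame defines single-valued metrics exactly when its monodromy lies in $K$. For a solution, Lemma \ref{sing} shows that in the coordinate $w=\log z$ at $p_l$ we have $\Omega_w\to\xi_l$, while the higher derivatives tend to $0$. So $q\in\Op(\gamma)$.

Conversely, let $F$ be a frame of $q\in\Op(\gamma)$ with monodromy in $K$. In the coordinate $w$ the matrix $\sff+q$ is bounded, so the periodic function $\log\|Fv_j\|^2$ is $O(|\re w|)$. Its Laplacian is $4e^{u_j}$, so its mean over $\im w$ is convex and grows at most linearly. Hence the masses are finite. Lemma \ref{sing} and the injectivity of $\kappa$ show that the strengths are $\gamma_{il}$.

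The frames of $q$ are $cF$, $c\in G$. We have $c\rho c^{-1}\subset K$ if and only if $c^*c$ commutes with $\rho$. In that case $c\in K(c^*c)^{1/2}$ and $(c^*c)^{1/2}\in Z_G(\rho)$. Two frames give the same solution exactly when they differ by an element of $K$.
\end{proof}

Proposition \ref{circle} and the maximum principle for the holomorphic functions $q_j$ give the following.

\begin{lem}\label{qbound}
In every coordinate disk, the oper of a solution satisfies $|q|\le C(\g,g,m,\Gamma)$ on $|z|\le\frac12$.
\end{lem}

\section{Asymptotic aspects of the monodromy}

Fix $(X,S)$ and let $t_n\to\infty$. A sequence of holomorphic maps $\Phi_n:\DD\to SL(r,\C)$ with $\Phi_n(0)=Id$ is called \emph{admissible with limit $A$} if the following hold.
\begin{itemize}
\item[(a)] $\partial_\zeta\Phi_n=t_n\Phi_nA_n$, where $A_n\to A$ locally uniformly.
\item[(b)] $\Phi_n(\sigma\zeta)=\rho_n(\sigma)\Phi_n(\zeta)J_{n,\sigma}(\zeta)$ for $\sigma\in\Pi$. Here $\rho_n:\Pi\to SL(r,\C)$ is a homomorphism, and $J_{n,\sigma}^{\pm1}$ is locally bounded, uniformly in $n$.
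\item[(c)] The eigenvalues of $A\,d\zeta$ descend to multivalued one-forms on $X\setminus S$, which are $O(|z|^{1/r-1}|dz|)$ at the points of $S$.
\end{itemize}

\begin{pro}\label{key}
There is a finite set $\Sigma\subset\Pi$ with the following property. Let $\Phi_n$ and $\tilde\Phi_n$ be admissible for the same $t_n$, with limits $A$ and $\tilde A$. If
\begin{equation}\label{close}
\frac1{t_n}\log\sum_{\sigma\in\Sigma}\big|\tr\rho_n(\sigma)-\overline{\tr\tilde\rho_n(\sigma)}\big|\to-\infty,
\end{equation}
then $A(\zeta)$ and $\tilde A(\zeta)$ have the same characteristic polynomial for every $\zeta$.
\end{pro}

The terms in (\ref{close}) may equal $-\infty$. We start with a local lemma. All vectors are rows.

\begin{lem}\label{local}
Let $\lambda_1,\dots,\lambda_R$ be holomorphic functions on a disk, any two of which are either identical or nowhere equal. Let $\omega_a$ be one-forms with $\re\omega_a=\re(\lambda_a\,d\zeta)$. Suppose that nowhere vanishing $\C^R$-valued functions $Y_n$ satisfy
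\[dY_n=t_nY_n\big(\diag(\omega_a)+o(1)\big),\qquad t_n^{-1}\log|Y_n|\to\psi,\]
locally uniformly. Then $\psi$ is subharmonic and $|\nabla\psi|\le\max|\lambda_a|$ almost everywhere. If $\psi$ is $C^1$, then for each point $\zeta_0$ there is an index $b$ such that $Y_{n,a}(\zeta_0)/|Y_n(\zeta_0)|\to0$ whenever $\lambda_a\ne\lambda_b$.
\end{lem}

\begin{proof}
Group the indices into classes $c$ according to the function $\lambda_a$, and put $\mu_{n,c}=\sum_{a\in c}|Y_{n,a}|^2/|Y_n|^2$. Then
\begin{equation}\label{grad}
t_n^{-1}d\log|Y_n|=\sum_c\mu_{n,c}\re(\lambda_c\,d\zeta)+o(1),
\end{equation}
which gives the gradient bound. After a rotation of $\zeta=x+\sqrt{-1}y$, we may work in a small square about $\zeta_0$ on which $|\re(\lambda_c-\lambda_{c'})|$ and $|\im(\lambda_c-\lambda_{c'})|$ are at least $\delta>0$ for $c\ne c'$.

On an open horizontal segment, number the classes by increasing $\re\lambda_c$. For each $k$, the function $\mu=\sum_{c>k}\mu_{n,c}$ satisfies
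\[\partial_x\mu=2t_n\sum_{c>k\ge c'}\re(\lambda_c-\lambda_{c'})\mu_{n,c}\mu_{n,c'}+o(t_n)\ge 2t_n\big(\delta\mu(1-\mu)-o(1)\big).\]
So for fixed $\epsilon>0$ and large $n$, the function $\mu$ crosses $[\epsilon,1-\epsilon]$ only upwards, and does so within a distance $O(1/t_n)$. Thus every subsequence has a further subsequence for which there is a nondecreasing step function $c(x)$ with $\mu_{n,c(x)}(x)\to1$ away from its jumps. By (\ref{grad}), $\psi_x=\re\lambda_{c(x)}$ almost everywhere on the segment. Hence $c(x)$ is determined by $\psi$, and the whole sequence converges. If $\psi$ is $C^1$ there are no jumps, which proves the last assertion.

In general, let $c(\zeta)$ be the class for which $\mu_{n,c}(\zeta)\to1$. It is a Borel function, defined at all but finitely many points of every horizontal segment. The jumps of $\psi_x$ are upward, so $\psi_{xx}\ge\re\lambda'_{c(\zeta)}(\zeta)$ in the sense of distributions. The same argument on vertical segments gives $\psi_{yy}\ge-\re\lambda'_{c(\zeta)}(\zeta)$, with the same function $c(\zeta)$. Hence $\Delta\psi\ge0$.
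\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: exact equality of characters.} Fix free generators of $\Pi$. The pairs of homomorphisms $\Pi\to SL(r,\C)$ with the same character form an algebraic set of tuples of matrices. By Hilbert's basis theorem, it is defined by the determinant conditions and by the equality of traces on a finite set $\Sigma$.

By (a) and (b), $\rho_n$ and $\tilde\rho_n$ are $O(e^{Ct_n})$ on the generators. Recall the H\"ormander-\L ojasiewicz inequality \cite{Ho}: a real polynomial $P$ with a zero satisfies $\operatorname{dist}(x,P^{-1}(0))^{k}\le C(1+|x|)^{k'}|P(x)|$ for some $k,k'>0$. With (\ref{close}), it gives representations $\varrho_n$ on $V=\C^r$ and $\tilde\varrho_n$ on $\tilde V=\C^r$ that have the same character and satisfy, on the generators,
\begin{equation}\label{err}
|\varrho_n-\rho_n|+|\tilde\varrho_n-\overline{\tilde\rho_n}|=O(e^{-Mt_n})\quad\text{for every }M .
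\end{equation}
Put $\Psi_n=\Phi_n\oplus\overline{\tilde\Phi_n}$.

\emph{Step 2: a local gauge.} Let $\lambda_1,\dots,\lambda_{2r}$ be the eigenvalues of $A\oplus\tilde A$. Their sums over subsets of indices are the eigenvalues of a holomorphic matrix function. So outside a discrete set $E\subset\DD$ these sums are locally holomorphic, and any two are locally either identical or nowhere equal.

Near a point outside $E$ there is an invertible holomorphic $P$ with $P^{-1}AP$ upper triangular. Indeed, an eigenvector can be chosen holomorphic and nonvanishing, and one proceeds by induction. Replace $P$ by $P\diag(1,\epsilon_n,\dots,\epsilon_n^{r-1})$, where $\epsilon_n\to0$ so slowly that $\epsilon_n^{-r}(\sup|A_n-A|+t_n^{-1})\to0$. Do the same for $\tilde A$ and take complex conjugates. We obtain a block diagonal $P_n$ with $\log\|P_n^{\pm1}\|=o(t_n)$ and
\begin{equation}\label{gauge}
d(\Psi_nP_n)=t_n\Psi_nP_n\big(\diag(\omega_a)+o(1)\big).
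\end{equation}
Here $\omega_a=\lambda_ad\zeta$ in the first block and $\omega_a=\overline{\lambda_ad\zeta}$ in the second. Fix $\zeta_0\notin E$ and such a gauge near $\zeta_0$, and put $\Lambda=\diag(\lambda_a(\zeta_0))$.

\emph{Step 3: invariant subspaces.} Let $L_n\subset V\oplus\tilde V$ be any $k$-dimensional subspaces invariant under $\varrho_n\oplus\tilde\varrho_n$. We claim that every limit point of $L_n\Psi_n(\zeta_0)P_n(\zeta_0)$ is invariant under $\Lambda$.

Let $y_n\in\bigwedge^k\C^{2r}$ be a unit vector representing $L_n$, and put $Y_n=y_n\bigwedge^k\Psi_n$. The functions $t_n^{-1}\log|Y_n|$ vanish at $0$ and are locally uniformly Lipschitz. Along a subsequence they converge to a function $\psi$. Apply Lemma \ref{local} to $Y_n\bigwedge^kP_n$, using a gauge (\ref{gauge}) near each point of $\DD\setminus E$. It shows that $\psi$ is subharmonic off $E$, hence on $\DD$ by continuity, and that $|\nabla\psi|\le k\max|\lambda_a|$.

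A generator $\sigma$ acts on $y_n$ through $\varrho_n\oplus\tilde\varrho_n$ by a scalar of modulus between $e^{-Ct_n}$ and $e^{Ct_n}$. On compact sets, $|Y_n|\ge e^{-Ct_n}$ and $\|\Psi_n\|\le e^{Ct_n}$. So (b) and (\ref{err}) show that $\psi\circ\sigma-\psi$ is constant. Thus $d\psi$ descends to $X\setminus S$, and $\Delta\psi$ descends to a nonnegative measure.

Let $\eta_\epsilon\ge0$ be a cut-off function that vanishes within distance $\epsilon$ of $S$, equals $1$ beyond distance $2\epsilon$, and has gradient $O(1/\epsilon)$. By (c),
\[\int\eta_\epsilon\,\Delta\psi=-\int\nabla\eta_\epsilon\cdot\nabla\psi=O(\epsilon^{1/r}).\]
Hence $\psi$ is harmonic. By the last part of Lemma \ref{local}, the Pl\"ucker vector of a limit subspace is an eigenvector of the derivation induced by $\Lambda$. The subspace is then fixed by the flow of $\Lambda$, and the claim follows.

\emph{Step 4: multiplicities.} Fix an eigenvalue $\lambda$ of $\Lambda$. For a subspace $L\subset V\oplus\tilde V$, let $\tau_n(L)$ be the trace of the product of two orthogonal projections: the one onto the $\lambda$-eigenspace of $\Lambda$ and the one onto $L\Psi_n(\zeta_0)P_n(\zeta_0)$. This is continuous in $L$, and
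\[\tau_n(W\oplus\tilde W)=\tau_n(W)+\tau_n(\tilde W)\quad\text{for }W\subset V,\ \tilde W\subset\tilde V .\]
For a $\Lambda$-invariant subspace the corresponding trace is an integer. So by Step 3, $\tau_n(L)$ is within $o(1)$ of an integer, uniformly over all subrepresentations $L$.

Since $\varrho_n$ and $\tilde\varrho_n$ have the same character, the factors of their composition series are isomorphic in pairs. Let $\iota:W/W_0\to\tilde W/\tilde W_0$ be one of these isomorphisms. The subrepresentations
\[L_s=\{(w,\tilde w)\in W\oplus\tilde W:\ s\,\iota(w+W_0)=\tilde w+\tilde W_0\},\qquad0\le s\le\infty,\]
form a continuous path from $W\oplus\tilde W_0$ to $W_0\oplus\tilde W$. Along it $\tau_n$ varies by $o(1)$. Therefore
\[\tau_n(W)-\tau_n(W_0)=\tau_n(\tilde W)-\tau_n(\tilde W_0)+o(1).\]
Summing over the factors gives $\tau_n(V)=\tau_n(\tilde V)+o(1)$. These two numbers are the multiplicities of $\lambda$ in $A(\zeta_0)$ and in $\tilde A(\zeta_0)$. So the characteristic polynomials agree off $E$, and hence everywhere.
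\end{proof}

\section{Proof of Main Theorems}

By Proposition \ref{corr}, Theorem \ref{Main2} amounts to counting the unitary opers in $\Op(\gamma)$. We may assume $d>0$.

\subsection{Finiteness and the bound (\ref{poly})}
Here the constants depend only on $\g,X,S$. Put $T=1+\Gamma$. Choosing linear right inverses of the residue maps, we find $q^\gamma\in\Op(\gamma)$ with $q^\gamma_j=O(T^{d_j})$. Identify $\cB$ with $\C^d$ by choosing a basis in each summand. For $a\in\cB$ and $t>0$ put
\[t\cdot a=(t^{d_j}a_j),\qquad\|a\|=\sum_j|a_j|^{1/d_j},\]
and let $\bar a$ be the conjugate of $a$ in these coordinates.

Let $F$ be the frame of $q=q^\gamma+t\cdot a$ with $F(0)=Id$, and let $t\ge T$. The map $\Phi=t^{-\sh}Ft^{\sh}$ satisfies
\begin{equation}\label{scaled}
\Phi^{-1}\partial_\zeta\Phi=t\Big(\sff+\sum_j(a_j+t^{-d_j}q^\gamma_j)s_j\Big).
\end{equation}
By (\ref{change}), it satisfies (b) with a conjugate of $\rho_q$ and with
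\[J_\sigma=\exp\big(\sigma''\se/(2t\sigma')\big)(\sigma')^{\sh}.\]
The $k$-th coefficient of the characteristic polynomial of $\sff+a$ is weighted homogeneous of degree $k$ in the $a_j$. It is therefore a section of $\cL^k$ vanishing on $S$, which gives (c). Consequently, if $t_n/T_n\to\infty$ and $a^{(n)}\to a$, the opers $q^{\gamma^{(n)}}+t_n\cdot a^{(n)}$ define an admissible sequence with limit $\sff+a$. The strengths $\gamma^{(n)}$ may vary with $n$.

Let $\chi_i(a)$ be the coordinates of all these coefficients, in bases of the spaces $H^0(X,\cL^k)$. Each $\chi_i$ is a polynomial with $\chi_i(t\cdot a)=t^{k_i}\chi_i(a)$, where $1\le k_i\le r$. The only common zero of the $\chi_i$ is $a=0$, by the third fact recalled in Section 3.

\medskip
\emph{Step 1: if $q^\gamma+a$ is unitary, then $\|a\|\le C_0T$.} Otherwise there are unitary opers $q^{\gamma^{(n)}}+t_n\cdot a^{(n)}$ with $t_n/T_n\to\infty$ and $a^{(n)}\to a\ne0$. Let $\tilde\rho_n$ be a conjugate of the monodromy with values in $K$. The constant maps $\tilde\Phi_n=Id$ are admissible with limit $0$, with representations $\tilde\rho_n$ and $J_{n,\sigma}=\tilde\rho_n(\sigma)^{-1}$. The traces are real, so (\ref{close}) holds. By Proposition \ref{key}, $\sff+a$ is nilpotent, a contradiction.

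\medskip
\emph{Step 2: discreteness.} Define a holomorphic map on $\C^{2d}$ by
\[H_{\gamma,t}(a,b)=\Big(\tr\rho_{q^\gamma+t\cdot a}(\sigma)-\overline{\tr\rho_{q^\gamma+t\cdot\bar b}(\sigma)}\Big)_{\sigma\in\Sigma}.\]
If $q^\gamma+t\cdot a$ is unitary, then $(a,\bar a)$ is a zero of $H_{\gamma,t}$. Let
\[Z_\infty=\{(a,b):\chi_i(a)=\chi_i(\bar b)\text{ for all }i\}.\]
For every compact set $\mathcal K$ disjoint from $Z_\infty$ there is a constant $C_{\mathcal K}\ge1$ such that
\begin{equation}\label{lower}
\log|H_{\gamma,t}|\ge-C_{\mathcal K}\,t\quad\text{on }\mathcal K,\qquad\text{whenever }t\ge C_{\mathcal K}T .
\end{equation}
Indeed, a sequence of counterexamples would contradict Proposition \ref{key}.

Put $\ell=r!$ and consider the holomorphic polynomial
\[Q(a,b)=\sum_i\Big(\chi_i(a)\overline{\chi_i(\bar b)}\Big)^{\ell/k_i}.\]
It is weighted homogeneous of degree $2\ell$. On $Z_\infty$ it is real, and
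\begin{equation}\label{Q}
Q=\sum_i|\chi_i(a)|^{2\ell/k_i}\ge c\,(\|a\|+\|b\|)^{2\ell}.
\end{equation}

Fix $\gamma$ and $t$, and let $(a,b)$ tend to infinity in the zero set of $H_{\gamma,t}$. With $s=\|a\|+\|b\|$, the point $(s^{-1}\cdot a,s^{-1}\cdot b)$ is a zero of $H_{\gamma,st}$. By (\ref{lower}) it approaches $Z_\infty$, so $\re Q(a,b)\to+\infty$ by (\ref{Q}). Thus $\re Q$ attains its minimum on each irreducible component of the zero set. By the maximum principle $Q$ is constant on the component, which is then compact and hence a point. So all zeros of $H_{\gamma,t}$ are isolated. With Step 1, this proves that $\nu$ is finite.

\medskip
\emph{Step 3: counting.} We use a Chern-Levine-Nirenberg argument, in the spirit of Oka's inequality \cite{FS}. Let $\beta=dd^c(|a|^2+|b|^2)$.

For every ball $B\subset\C^{2d}$ there is a compactly supported $C^2$ function $\Theta\ge0$ that is at least $1$ on $B$ and plurisubharmonic in a neighborhood of $Z_\infty$. To see this, choose $M$ so large that
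\[p=M+|a|^2+|b|^2-\re Q\ge1\quad\text{on }B .\]
The function $p$ is plurisubharmonic. Since $\ell>r\ge d_j$, (\ref{Q}) shows that $p<0$ on $Z_\infty$ outside some ball. Let $\Theta$ be $(p_+)^3$ multiplied by a cut-off function that equals $1$ near this ball and on $B$.

Let $B_{2d}$ be an open ball containing $\{\|a\|,\|b\|\le1\}$. For $k=2d,\dots,1$, let $\Theta_k$ be such a function for $B_k$, and let $B_{k-1}$ be a ball containing its support. There is a compact set $\mathcal K\subset B_0$, disjoint from $Z_\infty$, outside of which every $\Theta_k$ is plurisubharmonic. Let $t\ge C_{\mathcal K}T$ and $H=H_{\gamma,t}$. By (\ref{scaled}) we have $\log|H|\le Ct$ on $B_0$. So for $0<\epsilon<1$ the smooth plurisubharmonic function
\[v=t^{-1}\log(|H|^2+\epsilon)-C\]
is nonpositive on $B_0$ for a suitable $C$. By (\ref{lower}) it is bounded below on $\mathcal K$, uniformly in $\gamma,t,\epsilon$. Integration by parts gives
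\begin{align*}
\int_{B_k}(dd^cv)^k\wedge\beta^{2d-k}&\le\int v\,dd^c\Theta_k\wedge(dd^cv)^{k-1}\wedge\beta^{2d-k}\\
&\le C\int_{B_{k-1}}(dd^cv)^{k-1}\wedge\beta^{2d-k+1},
\end{align*}
because the integrand of the second integral is nonpositive outside $\mathcal K$. By induction,
\[\int_{B_{2d}}\big(dd^c\log(|H|^2+\epsilon)\big)^{2d}\le Ct^{2d}.\]

Near an isolated zero of $H$, these measures converge as $\epsilon\to0$ to $(dd^c\log|H|^2)^{2d}$. The limit has an atom at the zero, of mass at least a positive constant depending only on $d$ \cite[Chapter III, Sections 4 and 7]{De}. Hence
\begin{equation}\label{count}
\#\{(a,b)\in B_{2d}:H_{\gamma,t}(a,b)=0\}\le Ct^{2d}\quad\text{for }t\ge C_{\mathcal K}T .
\end{equation}
Taking $t=\max\{C_0,C_{\mathcal K}\}T$ and using Step 1, we obtain (\ref{poly}).

\subsection{The bound (\ref{unif})}
We use the structure $\R_{an,exp}$, generated by the real exponential function and the restrictions of real analytic functions to compact boxes. It is o-minimal \cite{DM}. Hence the finite fibers of a definable map have bounded cardinality \cite[Chapter 3]{vdD}. That unimodular local eigenvalues make monodromy definable is a known principle, see \cite{BaM}. We verify directly what we need.

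The moduli space of stable curves of genus $g$ with $m$ marked points is compact. So it suffices to prove (\ref{unif}) for the smooth fibers $X_s$ near the central fiber $X_0$ of a Kuranishi family $\mathcal X$ over a polydisk \cite[Chapters XI, XII]{ACG}. Near the $k$-th node of $X_0$ the family is given by $xy=s_k$, $|x|,|y|<3$, where $s_k$ is one of the coordinates of $s$. We let $s$ range over a small closed polydisk with $|s_k|\le\frac12$.

\medskip
\emph{Step 1: a bounded family of opers.} Let $\cL$ now denote the relative dualizing sheaf twisted by the marked points. For $k\ge2$ we have $H^1(X_s,\cL^k)=0$ on every fiber. So $H^1(\mathcal X,\cL^k)=0$, and the spaces $H^0(X_s,\cL^k)$ form a trivial vector bundle over the base.

Cover $\mathcal X$ by charts with relative coordinates, using $\log z$ at the marked points and $\log x$ at the nodes. The Schwarzian derivatives of the transition maps form a cocycle with values in $\cL^2$, which is a coboundary. This yields one oper depending holomorphically on $s$. All opers on a smooth fiber are then of the form $q(s,a)$, $a\in\C^{d+mN}$, with $q$ holomorphic in $s$ and affine in $a$. On a neck, in the coordinate $w=\log x$, the function $q$ is holomorphic in $(x,y,s,a)$.

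In each irreducible component of $X_0$ choose a coordinate disk avoiding the nodes and marked points, and extend it to the nearby fibers. Restriction to the concentric disks of radius $\frac12$ is injective on $H^0(X_0,\cL^k)$, hence uniformly injective for small $s$. By Lemma \ref{qbound}, the oper of any solution with strengths at most $\Gamma$ satisfies $|a|\le C_1$, with $C_1$ independent of $s$. Put
\[\mathcal T=\{(s,a):X_s\text{ is smooth},\ |a|\le C_1,\ q(s,a)\text{ is unitary}\}.\]

\emph{Step 2: $\mathcal T$ is definable.} By van Kampen's theorem, the monodromy group is generated by finitely many fixed words in two kinds of matrices. The first kind are transport matrices along paths that stay away from the nodes and marked points. They are holomorphic in $(s,a)$, also at $s_k=0$. The second kind are the transport matrices $T_k$ across the necks, along the segment from $w=0$ to $w=\Log s_k$, with the principal logarithm. It is a semialgebraic condition on finitely many matrices that they can be simultaneously conjugated into $K$. So it remains to define $T_k$.

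Consider the Banach space of series
\[v=c_0+\sum_{j>0}(c_jx^j+c_{-j}y^j),\qquad c_j\in\C^r,\quad\sum|c_j|<\infty .\]
Under the relation $xy=s_k$, multiplication by $x$ or $y$ has norm at most $1$. Right multiplication by $\sff+q$ is therefore a bounded operator $\mathcal M$, holomorphic in $(s,a)$ also at $s_k=0$. The function $Y=e^{\theta w}v$ solves $Y_w=Y(\sff+q)$ if and only if
\begin{equation}\label{floq}
(j+\theta)c_j=(\mathcal Mv)_j\quad\text{for all }j\in\mathbb Z .
\end{equation}
Let $(s,a,\theta)$ range over a neighborhood of the compact set given by our polydisk, $|a|\le C_1$ and $\theta\in[0,1]$. For a large fixed $I$, the equations with $|j|>I$ are uniquely solved by a Neumann series in terms of $\mathbf c=(c_j)_{|j|\le I}$. Then (\ref{floq}) reduces to a finite linear system
\begin{equation}\label{fin}
\mathcal D(s,a,\theta)\,\mathbf c=0 .
\end{equation}
The matrix $\mathcal D$ is holomorphic in $(s,a,\theta)$. The values $v(1,s_k)$ and $v(s_k,1)$ at the two ends of the segment are holomorphic in $(s,a,\theta)$ and linear in $\mathbf c$.

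If $(s,a)\in\mathcal T$, the monodromy around the neck is diagonalizable with unimodular eigenvalues. So there is a basis of solutions $e^{\theta_iw}v^{(i)}$, $1\le i\le r$, with $\theta_i\in[0,1]$. Here $v^{(i)}$ is holomorphic on $|s_k|/3<|x|<3$, and thus belongs to our Banach space. Conversely, whenever $r$ solutions $(\theta_i,\mathbf c^{(i)})$ of (\ref{fin}) have independent values $v^{(i)}(1,s_k)$, the matrix $T_k$ is determined by
\[v^{(i)}(1,s_k)\,T_k=e^{\theta_i\Log s_k}\,v^{(i)}(s_k,1),\qquad 1\le i\le r .\]
The function $e^{\theta\Log s_k}$ is definable for $\theta\in[0,1]$, since $\im\Log s_k$ is bounded. Thus $(s,a)\in\mathcal T$ if and only if $X_s$ is smooth, $|a|\le C_1$, such solutions exist for every neck, and the resulting generators can be conjugated into $K$. This is a definable condition.

\medskip
\emph{Step 3.} The map sending $(s,a)\in\mathcal T$ to $s$ and the residues of $q(s,a)$ is definable. Its fiber over $(s,\kappa(\gamma_1),\dots,\kappa(\gamma_m))$ is finite by Subsection 5.1. For strengths at most $\Gamma$ it has exactly $\nu$ elements, by Step 1. The cardinalities of the finite fibers are bounded, which proves (\ref{unif}) and completes the proof of Theorem \ref{Main2}. \hfill$\Box$

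\medskip
\noindent{\it Proof of Theorem \ref{Main1}.}
Apply Lemma \ref{sing} at infinity. A solution of (\ref{toda}) and (\ref{mass}) is then a solution on the sphere with the $m+1$ points $p_1,\dots,p_m,\infty$. By (\ref{GB}), its strengths at infinity are
\[\gamma_{i\infty}=\frac1\pi\sum_ja_{ij}M_j-2-\sum_l\gamma_{il}\le C(\g,m)(1+\Gamma).\]
If one of these numbers is at most $-1$, there is no solution. Otherwise every solution on the sphere with these strengths has masses $M_i$, since $(a_{ij})$ is invertible. Now apply Theorem \ref{Main2}, with $2d=(m+1)(r-N)-2r$. \hfill$\Box$

\medskip
\noindent{\it Remark.} Without sources, $q_j$ is entire and $O(|z|^{-d_j})$, so $q=0$. The frames are then $c\exp(z\sff)$, $c\in G$, and the solution space is $G/K$. For $SU(N+1)$ this is the theorem of Jost-Wang.

\medskip
The first corollary answers Question 1 of \cite{ChL}, for every Lie algebra and every surface.

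\begin{coro}
If the solutions on $(X,S)$ with given strengths are uniformly bounded on compact subsets of $X\setminus S$, then there are at most $C(\g,g,m,\Gamma)$ of them.
\end{coro}

\begin{proof}
By elliptic estimates, $\Omega$ and its derivatives are bounded at a fixed point $z_0$. So are $\sn(z_0)$ and hence $cF_\alpha(z_0)$, for $c\in Z_G(\rho_\alpha)$. Thus $Z_G(\rho_\alpha)$ is compact. As it is closed under $c\mapsto c^*$, it equals $Z_K(\rho_\alpha)$, and each family is a point.
\end{proof}

For $N=1$, the families are the equivalence classes in \cite{E3}: two metrics are equivalent if their developing maps differ by a M\"obius transformation.

\begin{coro}
The number of equivalence classes of conformal metrics of curvature $1$ on $X$, with prescribed cone angles at most $2\pi(1+\Gamma)$ at $m$ prescribed points $S$, is at most $C(g,m,\Gamma)$. It is also at most $C(X,S)(1+\Gamma)^{6g-6+2m}$.
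\end{coro}

The proof of (\ref{count}) did not use unitarity, so it applies to all opers with real traces.

\begin{coro}\label{real}
The opers $q^\gamma+a$ whose monodromy can be conjugated into a real form of $G$ form a closed discrete set. The number of them with $\|a\|\le t$ is $O(t^{2d})$ as $t\to\infty$.
\end{coro}

This includes holomorphic opers on a closed surface of genus $g\ge2$, which lie in $\Op(0)$ when one point is marked.

\end{document}
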